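\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\overline}
\newcommand{\pp}[1]{\medskip\noindent{\bf #1}}
\newenvironment{stm}[1]{\medskip\noindent{\bf #1.}\it}{\par\medskip}
\title{A second main theorem for almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{0. Introduction}

Let $M$ be a compact almost complex manifold, or a complex projective variety, and let $D_1,\dots,D_q$ be divisors in $M$. We ask how often an entire curve, i.e.\ a nonconstant holomorphic map $f:\C\to M$, has to meet them.

For hyperplanes in general position in $P^n(\C)$ the answer is classical (see \cite{Ru}). The total defect is at most $n+1$ for a linearly nondegenerate curve (Cartan) and at most $2n$ for any curve (Nochka). The complement of $2n+1$ hyperplanes is hyperbolic (Green \cite{Gr}). Eremenko and Sodin \cite{ES} extended the bound $2n$ to hypersurfaces of any degree. For almost complex structures the known results concern the plane. There Duval proved the theorems of Green \cite{Du1} and of Cartan \cite{Du2}; see also \cite{Sa}, and \cite{HC} for Brody curves. The proof in \cite{Du2} goes through the dual plane. It cannot be imitated in higher dimension, where there is usually no hypersurface besides the given ones.

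The question is unsettled on projective varieties too, as soon as the classes of the divisors are not proportional. Levin \cite[\S5]{Le} conjectured that the complement of $2m+1$ ample divisors, no $m+1$ of which meet, is complete hyperbolic and hyperbolically embedded. Using the method of Corvaja and Zannier \cite{CZ}, he obtained this for a number of divisors of the order of $m\dim M$. To our knowledge the other general bounds \cite{NW,Au,HL} also depend on the dimension or on the number of independent classes.

We treat both problems at once. Fix a $2$-form $\omega$ on $M$ which is positive on complex tangent lines. A $2$-form $\theta$ is \emph{nef} if for each $\delta>0$ there is a $1$-form $\alpha$ such that $\theta+d\alpha+\delta\omega$ is nonnegative on complex lines. It is \emph{ample} if $\theta-c\,\omega$ is nef for some $c>0$. The Chern forms of nef (ample) line bundles on a projective variety are nef (ample), and a closed form cohomologous to a taming form is ample. Divisors are defined in \S1. They include effective Cartier divisors and closed almost complex submanifolds of real codimension $2$. We write $\theta_i$ for a Chern form of $D_i$. A set of indices $I$ is called \emph{small} if two points of $M$ suffice to meet every $D_i$, $i\in I$.

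Let $\Delta_t$ be the disc $(|z|<t)$. Given an entire curve $f$ and a $2$-form $\gamma$, put
$$T_\gamma(r)=\int_1^r\int_{\Delta_t}f^*\gamma\ \frac{dt}t,\qquad T=T_\omega,\qquad N_i^{[k]}(r)=\int_1^rn_i^{[k]}(t)\frac{dt}t .$$
Here $n_i^{[k]}(t)$ counts the points of $\Delta_t$ sent to $D_i$, with multiplicities cut off at $k$. It is $0$ by convention if $f$ lies in $D_i$. We write $N_i$ when there is no cut-off.

\begin{stm}{Second main theorem}
Suppose that $\sum_{i\notin I}\theta_i-\gamma$ is nef for every small set $I$. Then for each $\eps>0$ there is an integer $k$ such that any entire curve of infinite area satisfies
$$T_\gamma(r)\le\sum N_i^{[k]}(r)+\eps T(r)\ \vert .$$
Moreover $T_\gamma(r)\le\sum N_i(r)+o(T(r))\ \vert$.
\end{stm}

The bar allows an exceptional set of radii of finite logarithmic measure. Neither nondegeneracy of $f$ nor transversality of the $D_i$ is assumed. For instance, let $\omega$ be symplectic, let $D_i$ be dual to $d_i[\omega]$ with $d_i$ a positive integer, and suppose that no $m+1$ of the $D_i$ meet. Applying the theorem to suitable multiples of the $D_i$ gives $(q-2m)T\le\sum N_i^{[k]}/d_i+\eps T\ \vert$. Without any proportionality we get the following.

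\begin{stm}{Picard theorem}
If $\sum_{i\notin I}\theta_i$ is ample for every small set $I$, then $M\setminus\bigcup D_i$ is hyperbolically embedded in $M$. If $M$ is projective it is also complete hyperbolic. The hypothesis holds for $q\ge 2m+1$ ample divisors no $m+1$ of which meet.
\end{stm}

This proves the above conjecture of Levin. The method also gives its counterpart over complex function fields: integral points have bounded height (\S6).

The number $2m+1$ is optimal, since $2m$ hyperplanes of $P^m(\C)$ meet a suitable line in only two points. One might hope for Cartan's constant once degenerate curves are excluded, as in the plane \cite{Du2}. This fails in dimension $3$.

\begin{stm}{Example}
There are an almost complex structure $J$ on $P^3(\C)$ tamed by the Fubini--Study form, six $J$-holomorphic planes in general position, and an entire curve which avoids them but lies in no proper closed almost complex submanifold.
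\end{stm}

For Zariski dense curves in projective varieties, Levin and Griffiths predict finer statements. We do not reach them, and our level $k$ is not effective. For recent progress on almost every irreducible hypersurface see \cite{GHX}.

As in \cite{ES}, we divide the proximity functions by the area and pass to the limit. The argument there needs all the divisors to share one characteristic function. We recover this situation by rescaling a second time, at a Lebesgue point of the limit measures, where they become proportional. We can then conclude with maxima of harmonic functions, as Eremenko does in \cite{Er} (see also \cite{BD}). Nonintegrability enters only through the Poincar\'e--Lelong formula with bounded error of \cite{Du2}.

The first two sections set up the divisors and the potential theory. The next two prove an estimate for discs and truncate it. We then derive the second main theorem and its consequences. The example is built in an appendix.

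\section*{1. Divisors}

We normalize $dd^c=\frac i\pi\partial\ba\partial$, so that $dd^c\log|z|$ is the Dirac mass at $0$. For a holomorphic disc $f$ we define $|df|$ by $f^*\omega=|df|^2dx\wedge dy$. On a singular variety, forms and metrics are called smooth when they extend locally to the ambient space, and inequalities between forms are tested on holomorphic discs.

\pp{a) Definition.} A \emph{divisor} $D$ is the zero set of a given smooth section $s$ of a hermitian line bundle $L$ with a unitary connection $\nabla$, such that $|s|\le1$ and
$$|\nabla^{0,1}s|\le C|s| .$$
Its Chern form is $\theta=\frac i{2\pi}\nabla^2$ and its proximity function is $\lambda=-\log|s|\ge0$. Tensor products define sums of divisors.

An effective Cartier divisor is an example, with $\nabla^{0,1}s=0$. On singular varieties we allow only these.

A closed almost complex submanifold $D$ of real codimension $2$ is another example. Its normal bundle $N$ is a complex line bundle. The pull-back of $N$ to a tubular neighborhood has a tautological section, which trivializes it off $D$. So the bundle and the section extend to $M$, giving $L$ and $s$. The section $s$ vanishes transversally on $D$, where $\nabla s$ is the complex linear projection $TM\to N$. Hence the smooth form $\nabla^{0,1}s$ vanishes on $D$, and it is $O(|s|)$.

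\pp{b) Poincar\'e--Lelong formula.} This paragraph is a version of \cite[\S3]{Du2}. Write $\nabla^{0,1}s=b\,s$ with $b$ a bounded $(0,1)$-form. Let $f$ be a holomorphic map from a connected Riemann surface to $M$. The connection makes $f^*L$ holomorphic. In a local holomorphic frame $e$ we have $s\circ f=we$ with $\ba\partial w=w\,f^*b$. Solve $\ba\partial g=f^*b$ locally, with $g$ in $W^{1,p}$ for some $p>2$. Then $w=e^gh$ with $h$ holomorphic.

So there are two cases. Either $f$ lies in $D$, and we put $f^*[D]=0$. Or the zeros of $s\circ f$ are isolated with positive winding numbers, and they form a positive divisor $f^*[D]$. In the second case $\lambda\circ f=-\log|e|-\log|h|-\operatorname{Re}g$, whence
\begin{equation}\label{PL}
dd^c(\lambda\circ f)=f^*\theta-f^*[D]+d\beta,\qquad |\beta|\le C|df| .
\end{equation}
Here $\beta=-\operatorname{Re}(\frac i\pi f^*b)$, and $C$ does not depend on $f$.

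\pp{c) Strata.} Let $\cS$ be the family of the sets $I$ such that the $D_i$, $i\in I$, have a common point. It contains the empty set and is stable under taking subsets. The small sets are the unions of two members of $\cS$. If $I\notin\cS$, then $\min_{i\in I}\lambda_i$ is bounded on $M$ by compactness. So there is a constant $C_0$ such that
\begin{equation}\label{strata}
\{i\ \vert\ \lambda_i(x)>C_0\}\in\cS\quad\text{for all }x\in M .
\end{equation}

\section*{2. Potential theory}

This section does not involve $M$. We work on the unit disc $\Delta$, and $\cS$ is any family of subsets of $\{1,\dots,q\}$ which is stable under taking subsets.

\pp{a) Compactness.}

\begin{stm}{Lemma}
Let $v_n\ge0$ be locally integrable functions on a disc with $dd^cv_n\le\mu_n+d\beta_n$. Suppose that the $\mu_n$ are positive measures of bounded mass and that the $1$-forms $\beta_n$ tend to $0$ in $L^1$. Then a subsequence either tends to $+\infty$ almost everywhere, or converges almost everywhere and in $L^1_{loc}$.
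\end{stm}

Indeed, extend $\mu_n$ and $\beta_n$ by $0$, and let $p_n$ be the convolution of $\log|z|$ with $\mu_n+d\beta_n$. The kernel and its gradient are locally integrable. So the part coming from $\beta_n$ tends to $0$ in $L^1$ of the disc, and the part coming from $\mu_n$ converges in $L^1$ along a subsequence.

The functions $p_n-v_n$ are subharmonic and at most $p_n$. By the submean inequality they are locally uniformly bounded from above. Hence a subsequence tends locally uniformly to $-\infty$ or converges in $L^1_{loc}$ \cite[Theorem 3.2.12]{Ho}. A last extraction gives convergence almost everywhere.

\pp{b) Two sides.} Let $u_1,\dots,u_q\ge0$ be functions on $\Delta$. Each of them is either locally integrable (we say \emph{finite}) or identically $+\infty$. Let $\sigma$ be a positive Radon measure. For finite $u_i$ we suppose that $dd^cu_i=a_i\sigma$ with $a_i\in L^1_{loc}(\sigma)$. For infinite $u_i$ we put $a_i=1$.

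\begin{stm}{Two sides lemma}
Suppose that $\{i\ \vert\ u_i(z)>0\}\in\cS$ for Lebesgue almost every $z$. Then, for $\sigma$-almost every $z$, the set $P=\{i\ \vert\ a_i(z)>0\}$ is the union of two members of $\cS$.
\end{stm}

When $\cS$ consists of the sets with at most one element, this is a form of the key lemma of \cite{ES}. We give a direct proof.

By differentiation of Radon measures \cite[Chapter 2]{Ma}, $\sigma$-almost every point $z$ has the following two properties. It is a Lebesgue point of each $a_i$ with respect to $\sigma$, and $\liminf_{r\to0}\sigma(B(z,r))/r^2>0$. Fix such a point. By the second property there are radii $r_j\to0$ with
$$\sigma(B(z,2r_j))\le5\,\sigma(B(z,r_j)) .$$

Pull everything back to $\Delta_2$ by $w\mapsto z+r_jw$ and divide by $\sigma(B(z,r_j))$. We get measures $\sigma_j$ of mass at most $5$ and functions $v_{i,j}\ge0$. After extraction $\sigma_j$ converges to a measure $\sigma_\infty$. This limit is nonzero, because each $\sigma_j$ gives mass $1$ to the unit disc. As $z$ is a Lebesgue point, for finite $u_i$ the measures $dd^cv_{i,j}$ have bounded total variation and tend to $a_i(z)\sigma_\infty$.

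By a) we may suppose that each $v_{i,j}$ tends almost everywhere to a function $v_i\ge0$. This function is either identically $+\infty$, or finite with $dd^cv_i=a_i(z)\sigma_\infty$. The hypothesis passes to the limit:
\begin{equation}\label{pos}
\{i\ \vert\ v_i(w)>0\}\in\cS\quad\text{for almost every }w\in\Delta_2 .
\end{equation}

If $P\in\cS$ there is nothing to prove, so suppose $P\notin\cS$. Let $P'$ be the set of those $i\in P$ for which $v_i$ is finite. Let $U$ be the logarithmic potential of $\sigma_\infty$. For $i\in P'$ we have, almost everywhere,
$$v_i=a_i(z)(U-h_i)$$
with $h_i$ harmonic and $h_i\le U$. By \eqref{pos}, at almost every point some $v_i$ with $i\in P'$ vanishes. Therefore $U=\max_{i\in P'}h_i$ almost everywhere.

Call a point \emph{good} if these relations and \eqref{pos} hold there, and if any two distinct functions among the $h_i$ take distinct values there. Almost every point is good. Take a good point $w_1$, and let $h$ be the function among the $h_i$ which realizes the maximum at $w_1$. Since $U$ is not harmonic, the set $(U>h)$ has positive measure. It contains a good point $w_2$.

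Now let $i\in P$. If $v_i$ is infinite, or if $h_i\neq h$, then $v_i(w_1)>0$. Otherwise $h_i=h$ and $v_i(w_2)>0$. So $P$ is covered by the two sets \eqref{pos} at $w_1$ and $w_2$. This proves the lemma.

\section*{3. Local estimate}

We return to $M$. Until the end of \S5 the form $\gamma$ satisfies the hypothesis of the second main theorem, and $c$ is a constant such that $|f^*\gamma|\le c\,f^*\omega$ for all holomorphic $f$. By a \emph{test function} we mean a continuous function $\chi\ge0$ with compact support in $\Delta$.

\begin{stm}{Local estimate}
Given a test function $\chi$ and $\eps>0$, there is a constant $C$ such that every holomorphic map $f:\Delta\to M$ satisfies
$$\int\chi\,f^*\gamma\ \le\ \sum_i\int\chi\,f^*[D_i]+\eps\int_\Delta f^*\omega+C .$$
\end{stm}

Suppose not, and let $f_n$ violate the estimate for $C=n$. The areas $A_n=\int_\Delta f_n^*\omega$ are then finite and tend to infinity. We extract subsequences without further notice.

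\pp{a) The limit measures.} Divided by $A_n$, the measures $f_n^*\omega$, $f_n^*\theta_i$ and $f_n^*\gamma$ converge to measures $\mu$, $\tau_i$ and $\tau$. The last two are bounded by a multiple of $\mu$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\frac1{A_n}\int_\Delta|df_n|\le\sqrt{\pi/A_n}\to0 .
\end{equation}
So $f_n^*d\alpha/A_n$ tends to $0$ as a distribution for every smooth $1$-form $\alpha$ on $M$. The nefness hypothesis then gives $\sum_{i\notin I}\tau_i-\tau+\delta\mu\ge0$ for all $\delta>0$. Hence
\begin{equation}\label{nef}
\sum_{i\notin I}\tau_i\ge\tau\quad\text{for every small }I .
\end{equation}

\pp{b) The limit potentials.} Consider the functions $\lambda_i\circ f_n/A_n$. If $f_n$ lies in $D_i$ for infinitely many $n$, we keep only these $n$ and put $u_i=+\infty$. Otherwise \eqref{PL} and \eqref{CS} allow us to apply \S2 a). In all cases we get a limit $u_i\ge0$, finite or identically infinite.

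If $u_i$ is finite, \eqref{PL} shows that the positive measures $f_n^*[D_i]/A_n$ converge as distributions. So they converge as measures, to a limit $\nu_i\ge0$ which satisfies
$$dd^cu_i=\tau_i-\nu_i .$$
If $u_i$ is infinite we put $\nu_i=0$. In both cases $\liminf\int\chi f_n^*[D_i]/A_n\ge\int\chi\,\nu_i$.

Finally, at almost every $z$ the inequality $u_i(z)>0$ forces $\lambda_i(f_n(z))\to\infty$. So $\{i\ \vert\ u_i(z)>0\}\in\cS$ almost everywhere, by \eqref{strata}.

\pp{c) Conclusion.} Apply the two sides lemma with $\sigma=\mu+\sum\nu_i$. At $\sigma$-almost every point the set $I=\{i\ \vert\ a_i>0\}$ is small. For $i\notin I$ the function $u_i$ is finite and $d\nu_i/d\sigma\ge d\tau_i/d\sigma$ at this point. Using \eqref{nef} we get
$$\sum_i\frac{d\nu_i}{d\sigma}\ \ge\ \sum_{i\notin I}\frac{d\tau_i}{d\sigma}\ \ge\ \frac{d\tau}{d\sigma} .$$
Thus $\sum\nu_i\ge\tau$. On the other hand, dividing the violated estimates by $A_n$ gives $\int\chi\,\tau\ge\sum\int\chi\,\nu_i+\eps$ in the limit. This contradiction proves the local estimate.

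\section*{4. Truncation}

For a disc $f$ put $\nu=\sum f^*[D_i]$. Let $\nu^{[k]}$ be the same sum, with the multiplicities of each term cut off at $k$.

\begin{stm}{Truncated estimate}
Given a test function $\chi$ and $\eps>0$, there are an integer $k$ and a constant $C$ such that every holomorphic map $f:\Delta\to M$ satisfies
$$\int\chi\,f^*\gamma\ \le\ \int\chi\,\nu^{[k]}+\eps\int_\Delta f^*\omega+C .$$
\end{stm}

We remove the points of high multiplicity and average the local estimate in the Poincar\'e metric of what remains. Each puncture will cost a fixed amount.

We may suppose that $\chi\le1$ and that $A=\int_\Delta f^*\omega$ is finite. Extend $\chi$ by $0$ and put $\delta=\eps/(3c+1)$. The integer $k$ is chosen at the end.

\pp{a) The punctured sphere.} Let $S$ be the finite set of the points of $(\chi>\delta)$ where some $f^*[D_i]$ has multiplicity at least $k$. Put $\Sigma=\C\setminus(S\cup\{2,3\})$, and let $\varpi:\HH\to\Sigma$ be the universal covering by the hyperbolic plane. The hyperbolic area of $\Sigma$ is $2\pi(\#S+1)$.

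By the Schwarz lemma the metric of $\Sigma$ dominates that of $\C\setminus\{2,3\}$. The latter is bounded from below on $\Delta$. So there is a radius $\eta>0$, \emph{independent of $S$}, with the following two properties.

(i) If $\varpi(x)$ lies in the support of $\chi$, then $\varpi$ maps the hyperbolic ball $B(x,\eta)$ into $\Delta$.

(ii) If $d(x,y)\le\eta$, then $|\chi(\varpi(x))-\chi(\varpi(y))|\le\delta$.

\pp{b) Averaging.} Let $K(x,y)\ge0$ be a continuous function of $d(x,y)$ which vanishes for $d(x,y)\ge\eta/2$ and satisfies $\int K(x,y)\,dx=1$. Here $dx$ is the hyperbolic area. Let $V$ be the area of a ball of radius $\eta$.

Identify $B(x,\eta)$ conformally with $\Delta$, center to center. Then $K(x,\cdot)$ becomes a test function which does not depend on $x$. For $x$ as in (i), the local estimate applied to $f\circ\varpi$ gives
$$\int K(x,\cdot)\ \varpi^*(f^*\gamma-\nu)\ \le\ \frac\delta V\int_{B(x,\eta)}\varpi^*f^*\omega+C_1 ,$$
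where $C_1$ is independent of $f$, $k$ and $x$.

Put $\phi=\max(\chi-2\delta,0)$. Multiply this inequality by $\phi(\varpi(x))$ and integrate over $x$ in a fundamental domain of the covering. By Fubini's theorem and invariance under the deck group we obtain
\begin{equation}\label{av}
\int_{\Delta\setminus S}\psi\,(f^*\gamma-\nu)\ \le\ \delta A+2\pi C_1(\#S+1) ,
\end{equation}
where $\psi(\varpi(y))=\int_\HH K(x,y)\phi(\varpi(x))\,dx$. By (ii) we have
$$\chi-3\delta\ \le\ \psi\ \le\ \max(\chi-\delta,0) .$$

\pp{c) Conclusion.} Replacing $\psi$ by $\chi$ in front of $f^*\gamma$ costs at most $3c\delta A$. Moreover $\psi$ vanishes outside $(\chi>\delta)$, and $\nu=\nu^{[k]}$ on $(\chi>\delta)\setminus S$. So \eqref{av} gives
$$\int\chi\,f^*\gamma\ \le\ \int_{\Delta\setminus S}\chi\,\nu^{[k]}+\eps A+2\pi C_1(\#S+1) .$$
Each point of $S$ has mass at least $\delta k$ for the measure $\chi\,\nu^{[k]}$. Choose $k\ge2\pi C_1/\delta$. Then $2\pi C_1\#S\le\int_S\chi\,\nu^{[k]}$, and the truncated estimate follows.

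\section*{5. Second main theorem}

Let $f$ be an entire curve of infinite area, and put $A(t)=\int_{\Delta_t}f^*\omega$. Fix a test function $\chi$ of Lebesgue integral $1$. Given $\eps>0$, take $k$ and $C$ from the truncated estimate.

\pp{a) Large discs.} Let $0<\eta\le1/4$ and $\rho=\eta t$. Apply the truncated estimate to the maps $w\mapsto f(x+\rho w)$. Then integrate over $x\in\Delta_{t-\rho}$ against the Lebesgue measure divided by $\rho^2$.

The test functions add up to a function with values in $[0,1]$, equal to $1$ on $\Delta_{t-2\rho}$ and to $0$ outside $\Delta_t$. The areas add up to at most $\pi A(t)$. We get
$$\int_{\Delta_t}f^*\gamma\ \le\ \sum n_i^{[k]}(t)+\pi\eps A(t)+c\,\bigl(A(t)-A((1-2\eta)t)\bigr)+\pi C\eta^{-2} .$$
Now integrate against $dt/t$ from $1$ to $r$, keeping $\eta$ fixed. The term with $c$ telescopes, and contributes at most $c\int_{(1-2\eta)r}^rA(t)\frac{dt}t\le4c\,\eta A(r)$. Therefore
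\begin{equation}\label{glob}
T_\gamma(r)\le\sum N_i^{[k]}(r)+\pi\eps T(r)+4c\,\eta A(r)+\pi C\eta^{-2}\log r .
\end{equation}

\pp{b) Choice of $\eta$.} Put $s=\log r$ and $Q=T/s$. As $A$ increases to infinity, so does $Q$. With a prime for $d/ds$ we have
$$A/T=Q'/Q+1/s .$$
The set of those $s\ge1$ where $Q'>Q^{5/4}$ has measure at most $\int_1^\infty Q'Q^{-5/4}ds$, which is finite. Outside this set take $\eta=Q^{-1/3}$. Then
$$\eta A\le(Q^{-1/12}+Q^{-1/3})\,T,\qquad \eta^{-2}\log r=Q^{-1/3}\,T .$$
So the last two terms of \eqref{glob} are $o(T)$. This is the first assertion of the theorem, up to renaming $\eps$. The exceptional set just defined depends only on $f$, and $N_i^{[k]}\le N_i$. Letting $\eps$ tend to $0$ gives the second assertion.

\section*{6. Picard and Siegel theorems}

\pp{a) Hyperbolicity.} Under the hypothesis of the Picard theorem, the second main theorem applies to $\gamma=c_0\,\omega$ for some $c_0>0$. Since $N_i^{[k]}\le kN_i^{[1]}$, it gives
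\begin{equation}\label{one}
T(r)\le C\sum N_i^{[1]}(r)\ \vert
\end{equation}
for all entire curves of infinite area.

Hyperbolic embedding means that the holomorphic maps $\Delta\to M\setminus\bigcup D_i$ have uniformly bounded derivative at $0$. Suppose that this fails. By Brody's lemma (see \cite{Ko}, and \cite{KO} for almost complex manifolds), reparametrizations of such maps converge locally uniformly to an entire curve $g$.

If $g$ does not lie in $D_i$, then the zeros of $s_i\circ g$ are isolated with positive winding numbers by \S1 b). Such a zero would persist for the approximating maps, so there is none. Thus $g^*[D_i]=0$ for all $i$. The same holds for the curve $g\circ\exp$, which has infinite area. This contradicts \eqref{one}.

In a projective variety, the complement of an effective Cartier divisor is complete hyperbolic as soon as it is hyperbolically embedded \cite[Chapter 3]{Ko}. Finally, if no $m+1$ of the $D_i$ meet, then a small set has at most $2m$ elements. For $q\ge2m+1$ ample divisors the sum $\sum_{i\notin I}\theta_i$ is then a nonempty sum of ample forms. The Picard theorem is proved.

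\pp{b) Function fields.} Let $p:M\to B$ be a surjective morphism from a projective variety to a smooth projective curve. Let $\omega$ be the Fubini--Study form of a very ample bundle $H$. The area of a section of $p$ is its height.

\begin{stm}{Siegel theorem}
Let $D_1,\dots,D_q$ be effective Cartier divisors on $M$, with $q\ge2m+1$. Suppose that on the generic fiber they are ample and no $m+1$ of them meet. Let $S\subset B$ be finite. Then the sections of $p$ which meet $\bigcup D_i$ only over $S$ have bounded height.
\end{stm}

For $e$ large, each bundle $\mathcal O(eD_i)\otimes H^{-1}$ is generated by its sections on the generic fiber. After a twist by a line bundle coming from $B$, it therefore has sections on $M$ whose common zeros lie in finitely many fibers. Let $\psi_i$ be the logarithm of the norm of the vector formed by these sections.

Enlarge $S$ so that over $B\setminus S$ the $\psi_i$ are finite and no $m+1$ of the $D_i$ meet. Let $\ell\ge1$ be a function on $B$ which is continuous off $S$ and has logarithmic poles on $S$. By the Nullstellensatz there is a constant $C$ such that
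\begin{equation}\label{null}
|\psi_i|\le C\,\ell\circ p,\qquad \min_{i\in I}\lambda_i\le C\,\ell\circ p\quad\text{if }\#I=m+1 .
\end{equation}
Every section $f$ satisfies $e\,f^*\theta_i-f^*\omega+dd^c(\psi_i\circ f)\ge-\kappa$, where $\kappa$ is a fixed $2$-form on $B$.

Suppose that there are sections $f_n$ as in the statement whose areas $A_n$ tend to infinity. Take limits as in \S3 a) and b), on finitely many coordinate discs covering $B$. The limit $\mu$ is a probability measure on $B$. By \eqref{null} the functions $\psi_i\circ f_n$ are bounded in $L^1$, so
$$e\,\tau_i\ge\mu\quad\text{for all }i .$$
Again by \eqref{null}, at almost every point at most $m$ of the $u_i$ are positive.

Outside $S$ the $\nu_i$ vanish. Apply the two sides lemma there, with $\sigma=\mu$ and with $\cS$ the family of sets of at most $m$ elements. All $q$ densities $a_i$ are positive $\mu$-almost everywhere, and $q>2m$. So $\mu$ is carried by $S$.

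Now let $x\in S$. By \eqref{null}, after extraction, the multiplicity of $f_n^*[D_i]$ at $x$ stays bounded for all but at most $m$ indices. Also $u_i$ is finite near $x$ for all but at most $m$ indices. So some index has both properties. For this index $\nu_i=0$ near $x$, and $u_i$ is a nonnegative subharmonic function with $e\,dd^cu_i\ge\mu$. The Riesz measure of a subharmonic function bounded from below has no atom. Hence $\mu(\{x\})=0$. We conclude that $\mu=0$, a contradiction.

\section*{7. Appendix}

We construct the example of the introduction. We use affine coordinates $(x,y)$ on $P^3(\C)$, with $y=(y_1,y_2)$. The six planes are
$$x+l_j(y)=0\quad(j=1,2,3),\qquad 1+l_j(y)=0\quad(j=4,5,6) ,$$
where the $l_j$ are generic linear forms. They are in general position.

\pp{a) The curve.} Fix an irrational number $\alpha>0$. Take two smooth functions $\chi_1,\chi_2$ of $t=\operatorname{Re}z$. The first is $1$ for $t\le1$ and $0$ for $t\ge2$. The second is $0$ for $t\le-2$ and $1$ for $t\ge-1$. Put
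$$f(z)=\bigl(e^z,\ \eps\chi_1e^{(1+\alpha)z},\ \eps\chi_2e^{-\alpha z}\bigr) .$$
Along $f$ we have $|y|\le C\eps\min(1,|x|)$. So $f$ avoids the six planes when $\eps$ is small.

We have $\chi_2=1$ on the support of $\chi_1'$, and $\chi_1=1$ on the support of $\chi_2'$. Differentiating, we find along $f$
$$\frac{\partial y_1}{\partial\ba x}=a(x)\,\ba y_2,\qquad\frac{\partial y_2}{\partial\ba x}=b(x)\,\ba y_1 ,$$
with
$$a=\tfrac12\chi_1'(\log|x|)\,\frac{x\,|x|^{2\alpha}}{\ba x},\qquad b=\tfrac12\chi_2'(\log|x|)\,\frac{|x|^{-2\alpha}}{\ba x^{\,2}} .$$
The functions $a$ and $b$ are smooth and independent of $\eps$. They have disjoint compact supports in $\C^*$.

\pp{b) The structure.} Let $\psi(y)$ be a cut-off function with values in $[0,1]$, equal to $1$ for $|y|\le\delta$ and to $0$ for $|y|\ge2\delta$. Define $J$ by declaring the forms
$$dx,\qquad dy_1-\psi\,a\,\ba y_2\,d\ba x,\qquad dy_2-\psi\,b\,\ba y_1\,d\ba x$$
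to be of type $(1,0)$.

This structure is standard outside the compact set $(e^{-2}\le|x|\le e^2,\ |y|\le2\delta)$. On that set it differs from the standard one by $O(\delta)$. For $\delta$ small, $J$ is therefore tamed by the Fubini--Study form, and it is standard near the six planes. For $\eps$ small with respect to $\delta$, the curve $f$ is $J$-holomorphic by a).

\pp{c) Nondegeneracy.} As $\alpha$ is irrational, the translations of $z$ by $2\pi i\mathbf Z$ show that the closure of $f(\C)$ is invariant under the rotations $(x,y_1,y_2)\mapsto(x,e^{i\vartheta}y_1,e^{-i\vartheta}y_2)$. Take a point of $f(\C)$ where $a\neq0$. Near this point $b=0$, $\psi=1$ and $y_2\ne0$. The closure contains there a real $3$-manifold, so it lies in no closed curve.

Suppose that it lies in an almost complex submanifold $Y$ of real dimension $4$. Near our point the functions $x$ and $y_2$ are $J$-holomorphic. Their differentials are independent on $Y$. Indeed $dx$ does not vanish along $f$, while $dx=0$ and $dy_2\neq0$ in the direction of the rotation. So $(x,y_2)$ are holomorphic coordinates on $Y$.

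The form $dy_1-a\,\ba y_2\,d\ba x$ is of type $(1,0)$ on $Y$. In these coordinates this reads $\ba\partial y_1=a\,\ba y_2\,d\ba x$. Applying $\ba\partial$ gives $a\,d\ba y_2\wedge d\ba x=0$, which is false. So no such $Y$ exists.

\end{document}
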